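\documentclass[11pt, oneside]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Zg}{\mathcal{Z}}
\DeclareMathOperator{\interior}{int}

\title{Foliations transverse to pseudo-Anosov flows and Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Dehn fillings of a pseudo-Anosov mapping torus carry a foliation transverse to the suspension flow. The answer is given by finitely many linear systems in non-negative integers, read off from the veering triangulation. This is the pseudo-Anosov counterpart of the theorem of Jankins--Neumann and Naimi on Seifert fibered spaces. It applies to every transitive pseudo-Anosov flow on a closed oriented $3$-manifold, and it puts the existence of a transverse foliation in NP. For a hyperbolic fibered knot in a $\Z$-homology sphere, it gives the exact interval of surgeries that carry such a foliation, and hence the exact set on which there is one with zero Euler class.
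\end{abstract}

\maketitle

\section{Introduction}

Throughout, $3$-manifolds are compact, connected and oriented. Foliations have codimension one, are co-oriented, and have continuous tangent plane fields. A foliation is \emph{taut} if a closed transversal passes through every leaf. Which manifolds have taut foliations is predicted by the following.

\begin{conjecture}[The L-space Conjecture \cite{BGW,Juh}]\label{conj}
For an irreducible $\Q$-homology sphere $Y$, it is equivalent that $Y$ has a taut foliation, that $\pi_1(Y)$ is left-orderable, and that $Y$ is not an L-space.
\end{conjecture}

Much of the evidence comes from Dehn fillings of fibered manifolds. One constructs foliations for an interval of slopes, as in \cite{Rob,Kri,Nie}, and then deduces left-orderability. Hu \cite{Hu} does the second step by finding the slopes at which the Euler class vanishes, and Zhao \cite{Zha} by controlling the branching of the leaf space. The first step has been carried out one family at a time, and a construction does not say whether its interval is the largest possible. We solve this problem for foliations transverse to the pseudo-Anosov flow.

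\subsection{When is there a transverse foliation?}
Let $\varphi$ be a pseudo-Anosov map of a compact surface $S$, with all of its singularities on $\partial S\neq\emptyset$. Let $X$ be the mapping torus, $T_1,\dots,T_n$ its boundary tori, and $\Phi$ the suspension flow. We measure slopes on $T_i$ so that the closed orbits of $\Phi$ have slope $\infty$; see \S\ref{sec:notation}. Following Massoni and Zung \cite{MZ}, the \emph{ziggurat} $\Zg(\Phi)\subset\R^n$ is the set of boundary multislopes of foliations of $X$ positively transverse to $\Phi$.

For $s\in\Q^n$, we say that the filling $X(s)$ has a \emph{foliation transverse to $\Phi$} if one of these foliations meets each $T_i$ in circles of slope $s_i$. Capping off with meridian disks then gives a taut foliation of $X(s)$. Every transitive pseudo-Anosov flow on a closed $3$-manifold arises from such a filling, by drilling the singular orbits and the boundary of a Birkhoff section \cite{Fri,Bru}.

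When the monodromy is periodic, the corresponding problem was solved by Milnor and Wood, Eisenbud--Hirsch--Neumann \cite{EHN}, Jankins--Neumann \cite{JN} and Naimi \cite{Nai}. For a pair of pants times a circle, the boundary of the ziggurat is the graph of
\begin{equation}\label{eq:JN}
(r_1,r_2)\ \longmapsto\ \sup\Big\{\frac{p_1+p_2+1}{q}\ :\ q\geq1,\ \frac{p_1}{q}\leq r_1,\ \frac{p_2}{q}\leq r_2\Big\}.
\end{equation}
In the pseudo-Anosov case, Zung \cite{Zun} reduced the problem to one about homeomorphisms of the interval and approximated many ziggurats by computer. Massoni and Zung \cite{MZ} then proved that $\Zg(\Phi)$ has the convexity and rationality properties suggested by \eqref{eq:JN}. They point out that a complete description of $\Zg(\Phi)$ would essentially settle which fillings have transverse foliations. To our knowledge, no analogue of \eqref{eq:JN} was known.

\subsection{The formula}\label{sec:formula}
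Let $\tau$ be the veering triangulation of $X$ \cite{Ago,Gue}. Each triangle $f$ has one tetrahedron below it and one above it. The triangles incident to an edge $e$ lie on its \emph{left} or on its \emph{right}. The corners of the triangles form an oriented train track on $\partial X$.

An orientation of the three edges of a triangle is either cyclic or has a unique source. In the second case, a \emph{click} reverses the two edges at the source. Three clicks restore the original orientation.

Orient the six edges of each tetrahedron, independently for different tetrahedra. Each triangle $f$ then receives a lower and an upper orientation. We call the choice $o$ an \emph{orientation system} if, for every $f$, the upper orientation is obtained from the lower one by $0$, $1$ or $2$ clicks. Let $\rho(f,v)\in\{0,1\}$ count these clicks at the corner $v$, and let $\rho(f,e)$ count the resulting reversals of the edge $e$. A \emph{solution} is an orientation system together with integers $m_f\geq0$, equal to zero on cyclic triangles, such that
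\begin{equation}\label{eq:system}
\sum_{f\text{ left of }e}\big(2m_f+\rho(f,e)\big)=\sum_{f\text{ right of }e}\big(2m_f+\rho(f,e)\big)\qquad\text{for every edge }e.
\end{equation}
The weights $m_f+\rho(f,v)$ on the corners define a class $c(o,m)\in H_1(\partial X)$. Let $\mathcal{A}\subset\Q^n$ be the set of multislopes of those classes $c(o,m)$ that have a finite slope on every $T_i$. Inequalities between multislopes are understood in each coordinate.

\begin{theorem}\label{thm:main}
Let $\mathcal{U}\subset(\Q\cup\{+\infty\})^n$ and $\mathcal{L}\subset(\Q\cup\{-\infty\})^n$ be the sets of multislopes of upper and lower reduced diagrams, defined in \S\ref{sec:reduced}. Then $\mathcal{U}\cap\Q^n=\mathcal{L}\cap\Q^n=\mathcal{A}$, and
\[
\interior\Zg(\Phi)=\{s\in\R^n\ :\ l<s<u\ \text{ for some } l\in\mathcal{L},\ u\in\mathcal{U}\}.
\]
If $s\in\Q^n$ and $X(s)\not\cong S^2\times S^1$, then $X(s)$ has a foliation transverse to $\Phi$ if and only if $l<s<u$ for some $l\in\mathcal{L}$ and $u\in\mathcal{U}$.
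\end{theorem}

The points with an infinite coordinate record the directions in which the ziggurat is unbounded. They are given by finitely many variants of \eqref{eq:system}, described in \S\ref{sec:general}.

Without the terms $\rho$, the equations \eqref{eq:system} are the branch equations for surfaces carried by the $2$-skeleton of $\tau$. So the $m_f$ play the part of $p_1,p_2,q$ in \eqref{eq:JN}, and the clicks play the part of the $+1$. The next theorem makes this precise.

\begin{theorem}\label{thm:families}
The classes in $H_1(\partial X)$ of upper reduced diagrams form a finite union of families
\[
\{c_0+k_1[\partial\Sigma_1]+\dots+k_r[\partial\Sigma_r]\ :\ k_1,\dots,k_r\in\Z_{\geq0}\},
\]
where the $\Sigma_j$ are surfaces carried by the $2$-skeleton of $\tau$. On each family, the set of coordinates in which the multislope is $+\infty$ is constant. The families can be computed from $\tau$. The same holds for lower reduced diagrams.
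\end{theorem}

\begin{corollary}\label{cor:NP}
Given $\tau$, with its veering structure and peripheral bases, and given $s\in\Q^n$ in binary with $X(s)\not\cong S^2\times S^1$, the problem of deciding whether $X(s)$ has a foliation transverse to $\Phi$ is in \emph{NP}.
\end{corollary}

\subsection{Fibered knots and the Euler class}
Let $M$ be the exterior of a hyperbolic fibered knot of genus $g$ in a $\Z$-homology sphere. Let $\mu$, $\lambda$ and $\delta$ be its meridian, longitude and degeneracy slope, with $\mu$ and $\delta$ oriented to cross the fiber positively. We orient every slope $\alpha\neq\delta$ so that it crosses $\delta$ with the same sign as $\lambda$ does.

\begin{corollary}\label{cor:knots}
There is an open interval $I\subset\R P^1\setminus\{\delta\}$ containing $\lambda$, whose endpoints are rational and computable from the veering triangulation, with the following properties.
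\begin{enumerate}
\item For $\alpha\neq\delta$, the manifold $M(\alpha)$ has a foliation transverse to the suspension flow if and only if $\alpha\in I$.
\item If $\alpha=p\mu+q\lambda\in I$ and $p\neq0$, then such a foliation has zero Euler class if and only if $(2g-1)q\equiv1\pmod p$. In this case $\pi_1(M(\alpha))$ is left-orderable.
\end{enumerate}
\end{corollary}

The congruence is due to Hu \cite{Hu}, and rationality of the endpoints is in the spirit of \cite{MZ}. What is new is the exact determination of $I$.

\begin{remark}[Sources of the method]
The description of transverse foliations by interval homeomorphisms is Zung's. We use his theorem and two theorems of Massoni and Zung, stated in \S\ref{sec:cited}; the latter build on Massoni's construction of foliations from contact pairs \cite{Mas}. The new step is to eliminate the homeomorphisms. It is modeled on the use of step functions and interleaved orbits by Calegari and Walker \cite{CW}, and it resembles the imbalance argument for contact structures on circle bundles \cite{Gir}.
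\end{remark}

\begin{remark}[Relation to the L-space Conjecture]
We do not prove Conjecture \ref{conj}. A filling excluded by Theorem \ref{thm:main} may have a taut foliation that is not transverse to $\Phi$. Calegari and Thurston conjecture that every taut foliation of a hyperbolic $3$-manifold is almost transverse to some pseudo-Anosov flow (see \cite{MZ}), and Gabai and Li \cite{GL} show that there are finitely many such flows. Theorem \ref{thm:main} solves the transverse existence problem for each of them.
\end{remark}

\subsection*{Organization of the paper.}
In \S\ref{sec:foliations} we build transverse foliations from the triangulation and quote the results we need. In \S\ref{sec:diagrams} we encode closed boundary leaves by diagrams and simplify them by surgery; this is the heart of the proof. In \S\ref{sec:linear} we convert reduced diagrams into linear systems and prove Theorems \ref{thm:main} and \ref{thm:families} and Corollary \ref{cor:NP}. Fibered knots are treated in \S\ref{sec:knots}.

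\section{Foliations transverse to a suspension flow}\label{sec:foliations}

\subsection{Notation and conventions}\label{sec:notation}
We take $S$ to be the real oriented blow-up of a closed flat surface at a finite $\varphi$-invariant set containing the singularities. Then $\varphi$ is a diffeomorphism of $S$, and
\[
X=S\times\R\,/\,(z,t+1)\sim(\varphi(z),t).
\]
We call $t$ the \emph{time}. The flow $\Phi$ moves \emph{up}, in the direction of increasing time. It is smooth and tangent to $\partial X$, and it is nonwandering because its periodic orbits are dense.

On $T_i$ the flow is the suspension of a circle diffeomorphism. It has finitely many closed orbits, which come from the stable and unstable directions and share a class $\delta_i$. Orient $T_i$ so that $\partial S\cdot\delta_i>0$, and choose $\nu_i$ with $\nu_i\cdot\delta_i=1$. The class $c=a\nu_i+b\delta_i$ has \emph{degree} $\deg c=a=c\cdot\delta_i$ and, when $a>0$, \emph{slope} $b/a$.

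An oriented curve on $T_i$ is \emph{horizontal} if it crosses $\Phi$ transversely, with the same sign as $\partial S$. A closed horizontal curve has non-negative degree, and its degree is zero exactly when it misses the closed orbits. The closed orbits cut $T_i$ into open annuli, and in each annulus the space of orbits is a circle. Hence a simple closed horizontal curve in such an annulus meets each orbit of the annulus exactly once. Its class is $\delta_i$ or $-\delta_i$, and the sign depends only on the annulus. We call the annulus \emph{ascending} or \emph{descending} accordingly.

\subsection{The layered triangulation}
By \cite{Ago,Gue}, $\tau$ comes from a $\varphi$-periodic sequence of ideal triangulations of $S$ by saddle connections. Consecutive triangulations differ by a flip, and each edge belongs to only finitely many of them. The flips are the tetrahedra of $\tau$.

Let the flips occur at distinct times, periodically. Each edge $e$ is then present during a compact interval $J_e$, and each triangle $f$ during a compact interval $I_f$. The manifold $X$ is the union of the prisms $f\times I_f$. We count edges, triangles and flips modulo the deck transformation, and we count repeated incidences separately. We use two evident facts.
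\begin{itemize}
\item On each side of $e$, the intervals $I_f$ of the adjacent triangles subdivide $J_e$.
\item Exactly one edge of $f$ is created at the start of $I_f$, and exactly one is destroyed at the end of $I_f$.
\end{itemize}
Collapsing the prisms along $\Phi$ gives the $2$-skeleton of $\tau$, a branched surface $B$.

A triangle meets $\partial S$ in three arcs, its \emph{corners}, which we orient as $\partial S$. An edge $e$ has two \emph{ends} $x$ and $\bar x$. At one end $\partial S$ crosses $e$ from left to right, and at the other from right to left. The \emph{wall} $x\times J_e$ is an orbit segment in $\partial X$. No saddle connection has a stable or unstable direction, so the wall lies in one of the open annuli. We call $x$ \emph{ascending} or \emph{descending} as that annulus is; this is the veering color of $e$.

The corners and ends are the branches and switches of the train track $B\cap\partial X$. Weights on the corners that satisfy the switch conditions determine a class in $H_1(\partial X)$, and this class is linear in the weights.

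\subsection{Foliations from interval maps}\label{sec:Fh}
For each edge $e$, let $h_e$ be an increasing diffeomorphism of $J_e$ that is the identity near the endpoints. Choose thin collars $e\times[0,1]$ in $S$, so that edges present at the same time have disjoint collars. Choose a smooth function $\beta\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. In $(e\times[0,1])\times J_e$, replace the level surfaces of time by the graphs
\[
t=(1-\beta(u))\,t_0+\beta(u)\,h_e(t_0),\qquad t_0\in J_e,
\]
where $u\in[0,1]$ increases from left to right.

This gives a smooth foliation $\F(h)$, positively transverse to $\Phi$ and transverse to $\partial X$. The maps $h_e$ need not satisfy any relation. A boundary leaf runs along a corner at constant time. When it crosses $e$ from left to right its time changes by $h_e$, and when it crosses from right to left its time changes by $h_e^{-1}$.

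\subsection{Two results from the literature}\label{sec:cited}
The pair $(X,\Phi)$ satisfies the standing assumptions of \cite{MZ}: the flow is smooth, nonsingular and nonwandering, its restriction to $\partial X$ is Reebless with slope $\infty$, and $X$ is neither a solid torus nor $T^2\times I$.

\begin{theorem}[Massoni--Zung, Theorems D and E in \cite{MZ}]\label{thm:MZ}
\leavevmode
\begin{enumerate}
\item If $l,u\in\Zg(\Phi)$ and $l\leq s\leq u$, then $s\in\Zg(\Phi)$.
\item A multislope $s\in\Q^n$ is realized by a foliation positively transverse to $\Phi$ that meets $\partial X$ in circles if and only if either $s\in\interior\Zg(\Phi)$, or $\Phi$ is the suspension flow of a fibration with compact planar fibers of multislope $s$.
\end{enumerate}
\end{theorem}

In the second alternative of (2), $X(s)\cong S^2\times S^1$. If every $s_i$ has denominator at least $3$, then $\Phi$ blows down to a pseudo-Anosov flow on $X(s)$. Its singular orbits are the cores, and its veering triangulation is $\tau$.

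\begin{theorem}[Zung \cite{Zun}]\label{thm:Zung}
For such $s$, every foliation of $X(s)$ positively transverse to this flow restricts to a foliation of $X$ that is carried by $B$, after splitting open leaves.
\end{theorem}

\section{Diagrams of closed boundary leaves}\label{sec:diagrams}

\subsection{Diagrams}
Suppose that each triangle $f$ is given a finite word $W_f$ in its three corners. We call the letters \emph{marks} and read them in order of increasing time. Let $e$ be an edge of $f$. The \emph{trace} of $W_f$ on $e$ is obtained by deleting the marks at the corner opposite $e$, and replacing each other mark by the end of $e$ that its corner touches. Concatenating the traces along one side of $e$, in order of time, gives a word in $x$ and $\bar x$.

The collection $D=(W_f)$ is a \emph{diagram} if, for every edge $e$, the words on the two sides of $e$ are equal. We denote the common word by $W_e$. The two marks that give the same letter of $W_e$ are joined by a \emph{chord}, directed as $\partial S$ crosses $e$ at that end. Every mark has one incoming and one outgoing chord. So the marks and chords form a collection of closed curves on $\partial X$. Let $c_i(D)\in H_1(T_i)$ be the total class of the curves on $T_i$.

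We call $D$ \emph{positive} if $\deg c_i(D)>0$ for all $i$. In that case $s(D)\in\Q^n$ denotes its multislope.

\begin{lemma}\label{lem:realize}
The curves of a diagram $D$ are closed boundary leaves of some $\F(h)$. In particular they are disjoint, simple, essential and horizontal. If $D$ is positive, then $s(D)\in\Zg(\Phi)$.
\end{lemma}

\begin{proof}
Place the marks of $W_f$ at increasing times in the interior of $I_f$. The chords at $e$ give an increasing bijection between two finite subsets of the interior of $J_e$. Extend it to $h_e$. This proves the first statement.

If $D$ is positive, then each $T_i$ contains a closed leaf of positive degree. All closed leaves on $T_i$ are parallel to this one and have non-negative degree, so they are coherently oriented. Thus the boundary foliation is Reebless, and its slope is that of $c_i(D)$.
\end{proof}

\subsection{From a foliation to a diagram}
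Closed boundary leaves do not immediately give a diagram, because two corners may lie in the same sheet of a leaf. We remove such ties by passing to step functions.

\begin{proposition}\label{prop:discretize}
Let $s\in\R^n$. Suppose that $B$ carries a lamination having, on each $T_i$, a closed boundary leaf $\gamma_i$ of positive degree and slope greater than $s_i$. Then there is a positive diagram $D$, with exactly one curve on each $T_i$, such that $s(D)>s$.
\end{proposition}

\begin{proof}
Finitely many sheets of the lamination over each triangle $f$ contain an arc of some $\gamma_i$. Assign them times in the interior of $I_f$, respecting their order. The lamination matches the relevant sheets across each edge in an order-preserving way. Extending these matchings, we obtain $h$ such that the $\gamma_i$ are closed boundary leaves of $\F(h)$.

\emph{Step 1: approximate leaves.} Fix $i$ and put $\ell(a\nu_i+b\delta_i)=b-s_ia$. Regard $\deg$ and $\ell$ as linear functions on the universal cover of $T_i$. Each lifted boundary leaf is trapped between two lifts of $\gamma_i$.

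A leaf also crosses a closed orbit of $\Phi$ at bounded intervals, always in the same direction. Otherwise, by compactness and the Poincar\'e--Bendixson theorem, one of the annuli would contain a closed leaf of degree zero, and this leaf would intersect $\gamma_i$.

Since $\deg\gamma_i>0$ and $\ell(\gamma_i)>0$, there is therefore $L$ such that both $\deg$ and $\ell$ increase by at least $2$ along every leaf segment of length $L$. By uniform continuity there is $\eta>0$ with the following property. If a path follows the leaves, except for a jump of size at most $\eta$ at each wall, then both functions increase by at least $1$ along each subpath of length $L$. A closed path of this kind has positive degree and slope greater than $s_i$. Choose one $\eta$ that works for all $i$.

\emph{Step 2: step functions.} For each edge $e$, choose times $a_0<a_1<\dots<a_k$ on its left and $b_1<\dots<b_k$ on its right, all in the interior of $J_e$. Let $b_0$ and $b_{k+1}$ be the endpoints of $J_e$. Consider the following rule for crossing $e$.
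\begin{itemize}
\item A path arriving from the left at a time in $(a_{j-1},a_j)$ leaves at time $b_j$.
\item A path arriving from the right at a time in $(b_j,b_{j+1})$ leaves at time $a_j$.
\end{itemize}
We take the staircase with corners $(a_{j-1},b_j)$ and $(a_j,b_j)$ so close to the graph of $h_e$ that this rule differs from $h_e^{\pm1}$ by at most $\eta$. We also arrange that no chosen time is the time of a flip, and that the chosen times lying in any one triangle are distinct.

The extreme times $a_0$ and $a_k$ are chosen last, very near the endpoints of $J_e$. Only one edge of a triangle is created with it, and only one is destroyed with it. So we can make $a_0$ the earliest chosen time in its triangle, and $a_k$ the latest in its triangle.

Each chosen time is an exit time into a definite corner of a definite triangle. Follow that corner to the next edge. Our choices ensure that the rule applies there, and it yields another chosen time. This defines a self-map of the finite set of chosen times belonging to $T_i$. Pick one periodic orbit for each $i$, and take its points as marks.

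\emph{Step 3: the marks form a diagram.} Every mark has exactly one incoming and one outgoing chord. It suffices to show that the chords at an edge $e$ do not cross. Two chords with the same direction do not cross, because the rule is monotone. Consider a chord from $a\in(a_{j-1},a_j)$ to $b_j$ and a chord from $b\in(b_l,b_{l+1})$ to $a_l$. Then
\[
a<a_l\iff j\leq l\iff b_j<b,
\]
so they do not cross either. Hence the two words at $e$ agree. By Step 1, the diagram is positive and $s(D)>s$.
\end{proof}

\subsection{Surgery and reduced diagrams}\label{sec:reduced}
A \emph{repetition} of the end $x$ is an occurrence of two consecutive letters $xx$ in $W_e$. Thus $xxx$ contains two repetitions. A diagram with no repetitions is \emph{alternating}.

Suppose that $D$ has exactly one curve $c$ on $T_i$, that $\deg c>0$, and that an end $x$ on $T_i$ is repeated. Let the two chords of the repetition be $p_1\to q_1$ and, above it, $p_2\to q_2$. They divide the marks of $c$ into two arcs. The arc $A^+$ runs from $q_2$ to $p_1$, and the arc $A^-$ runs from $q_1$ to $p_2$. Let $D^\pm$ be obtained from $D$ by keeping $A^\pm$ and deleting $A^\mp$.

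\begin{lemma}\label{lem:surgery}
Both $D^+$ and $D^-$ are diagrams with fewer marks than $D$. They have the same curves as $D$ on the other tori, and a single curve $c^\pm$ on $T_i$. Moreover $c=c^++c^-$ in homology, $c\cdot c^\pm=\pm1$, and the following hold.
\begin{enumerate}
\item If $\deg c^+>0$, then $c^+$ has greater slope than $c$.
\item If $\deg c^+=0$, then $\deg c=1$ and $x$ is ascending.
\item Suppose $\deg c=1$. If $x$ is ascending then $c^+=\delta_i$, and if $x$ is descending then $c^-=-\delta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each chord other than the two given ones has both of its marks kept or both deleted. Of the two given chords, one mark is kept on each side of $e$. Since the two letters are equal and consecutive, the words on the two sides still agree. In $D^+$ the new chord is $p_1\to q_2$, and in $D^-$ it is $p_2\to q_1$. This gives the first assertions and the formula $c=c^++c^-$.

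The curve $c^+$ is homotopic to a subarc of $c$ followed by the upward segment of the wall from $q_1$ to $q_2$. The interior of this segment misses $c$. After a small upward push, the loop crosses $c$ exactly once, in the upward direction. So $c\cdot c^+=1$, and hence $c\cdot c^-=-1$.

Write $c=a\nu_i+b\delta_i$ and $c^+=a'\nu_i+b'\delta_i$, so that $ab'-ba'=1$. This gives (1). If $a'=0$, then $a=b'=1$. So $c^+$ is a horizontal curve of class $\delta_i$ through the wall of $x$, which gives (2).

Both $c^+$ and $c^-$ have non-negative degree by Lemma \ref{lem:realize}. If $\deg c=1$, one of them therefore has degree zero. Its class is $\delta_i$ if $x$ is ascending and $-\delta_i$ if $x$ is descending. Since $c\cdot\delta_i=1$ and $c\cdot c^\pm=\pm1$, we obtain (3).
\end{proof}

So a repetition either raises the slope to a new finite value or splits off a loop parallel to the flow. In the second case the slope can be raised without bound.

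Say that a positive diagram \emph{spirals up} on $T_i$ if $\deg c_i(D)=1$ and some ascending end on $T_i$ is repeated. There is then only one curve on $T_i$, by Lemma \ref{lem:realize}.

\begin{lemma}\label{lem:pump}
If $D$ spirals up on $T_i$, then there is a diagram $D'$ with $c_i(D')=c_i(D)+\delta_i$ and the same classes on the other tori. It spirals up on every torus on which $D$ does.
\end{lemma}

\begin{proof}
Take a repetition of an ascending end $x$ on $T_i$. Replace each mark of $A^+$ by two consecutive copies of itself. For a chord inside $A^+$, this doubles the same letter on both sides of its edge. At the given repetition it doubles $p_1$ on one side and $q_2$ on the other, so $xx$ becomes $xxx$ on both sides. The result is therefore a diagram. Its weights exceed those of $D$ by the weights of $c^+$, and $c^+=\delta_i$ by Lemma \ref{lem:surgery}(3). Doubling marks destroys no repetition.
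\end{proof}

A positive diagram is \emph{upper reduced} if
\begin{enumerate}
\item[(R1)] each repeated end is ascending and lies on a torus where $\deg c_i(D)=1$, and
\item[(R2)] each end has at most one repetition.
\end{enumerate}
Its \emph{multislope} $s^+(D)$ is obtained from $s(D)$ by putting $+\infty$ in each coordinate where $D$ spirals up. \emph{Lower reduced} diagrams and their multislopes $s^-(D)$ are defined in the same way, with ``descending'' and $-\infty$. The sets in Theorem \ref{thm:main} are
\[
\mathcal{U}=\{s^+(D): D\text{ upper reduced}\},\qquad \mathcal{L}=\{s^-(D): D\text{ lower reduced}\}.
\]

\begin{proposition}\label{prop:reduce}
Let $s\in\R^n$. Suppose that there is a positive diagram with one curve on each torus and multislope greater than $s$. Then there is an upper reduced diagram $D$ with $s^+(D)>s$.
\end{proposition}

\begin{proof}
Call a positive diagram with one curve on each torus \emph{good} if, for each $i$, it has slope greater than $s_i$ on $T_i$ or spirals up on $T_i$. Let $D$ be a good diagram with the fewest marks. We show that $D$ is upper reduced.

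Surgery on $T_i$ deletes only marks on $T_i$. It therefore preserves the slopes and the repetitions on the other tori, and we need only watch $T_i$.

Suppose that an end $x$ on $T_i$ is repeated and that $\deg c^+>0$. If $D$ has slope greater than $s_i$ on $T_i$, then so does $D^+$, by Lemma \ref{lem:surgery}(1). Otherwise $D$ spirals up on $T_i$, and $\deg c=1$. By Lemma \ref{lem:surgery}(3), $x$ is descending and $c^-=-\delta_i$. The deleted marks lie on $c^-$, which is contained in a descending annulus. So no letter at an ascending end is deleted, and $D^+$ still spirals up. In both cases $D^+$ is good, contradicting minimality. Hence $\deg c^+=0$ for every repetition, and (R1) follows from Lemma \ref{lem:surgery}(2).

Now suppose that $x$ has two repetitions, and do surgery at one of them. The curve $c^+$ has class $\delta_i$, so it meets each orbit of its annulus once. In particular it crosses the wall of $x$ only once. Passing to $D^-$ therefore deletes exactly one letter $x$ from $W_e$, at the chosen repetition, and possibly some letters $\bar x$. A repetition of $x$ remains, and $\deg c^-=1$. So $D^-$ spirals up on $T_i$ and is good. This again contradicts minimality, and proves (R2).
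\end{proof}

Reversing time reverses all words and slopes, and it exchanges ascending and descending ends. So Proposition \ref{prop:discretize}, Lemma \ref{lem:pump} and Proposition \ref{prop:reduce} also hold for lower reduced diagrams, with the inequalities reversed.

\section{The linear systems}\label{sec:linear}

\subsection{Alternating diagrams}

\begin{lemma}\label{lem:alternating}
The corner weights of alternating diagrams are exactly the weights $m_f+\rho(f,v)$ of solutions of \eqref{eq:system}.
\end{lemma}

\begin{proof}
Let $D$ be alternating. Travel up one side of an edge $e$. At each tetrahedron that we pass, orient $e$ away from the end that comes next in $W_e$. After the last letter, orient $e$ toward the end last read. If $W_e$ is empty, use one fixed orientation throughout. The two sides have the same word, so they give the same orientation in the tetrahedron that creates $e$, and also in the one that destroys it. We have thus oriented the edges of every tetrahedron.

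When we read a mark at a corner $v$, both edges at $v$ point away from $v$, and the mark reverses them. So each mark is a click. If $W_f$ has length $3m_f+r$ with $0\leq r\leq 2$, then the upper orientation of $f$ differs from the lower one by $r$ clicks. A cyclic triangle has no marks. The corner $v$ has $m_f+\rho(f,v)$ marks, and the trace on $e$ has length $2m_f+\rho(f,e)$. Equation \eqref{eq:system} says that the two words at $e$ have equal length.

Conversely, given a solution, let $W_f$ record the corners at which $3m_f+r$ successive clicks occur, where $r=\sum_v\rho(f,v)$. Along each side of $e$ the resulting word alternates, because every letter reverses $e$. Its first letter is determined by the orientation of $e$ in the tetrahedron that creates it. By \eqref{eq:system} the two words have the same length, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
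A reduced diagram has finite multislope exactly when it is alternating. So $\mathcal{U}\cap\Q^n=\mathcal{L}\cap\Q^n=\mathcal{A}$ by Lemma \ref{lem:alternating}.

Suppose that $l<s<u$ with $l\in\mathcal{L}$ and $u\in\mathcal{U}$. Applying Lemma \ref{lem:pump} and its lower version enough times, we obtain positive diagrams $D_0$ and $D_1$ with $s(D_0)<s<s(D_1)$. Both multislopes lie in $\Zg(\Phi)$ by Lemma \ref{lem:realize}. By Theorem \ref{thm:MZ}(1), so does the box between them. Hence $s\in\interior\Zg(\Phi)$.

Conversely, let $s\in\interior\Zg(\Phi)$. Choose a rational $s'>s$ in $\interior\Zg(\Phi)$ whose denominators are all at least $3$. By Theorem \ref{thm:MZ}(2), $X(s')$ has a foliation transverse to $\Phi$. By Theorem \ref{thm:Zung}, $B$ carries a lamination with a closed boundary leaf of slope $s'_i$ on each $T_i$. Propositions \ref{prop:discretize} and \ref{prop:reduce} now give $u\in\mathcal{U}$ with $u>s$. In the same way we find $l\in\mathcal{L}$ with $l<s$.

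The last statement of the theorem follows from Theorem \ref{thm:MZ}(2).
\end{proof}

\subsection{Reduced diagrams}\label{sec:general}
We now allow the repetitions permitted by (R1) and (R2). First observe that if a word in three corners has three alternating traces, then it is a prefix of $\pi\pi\pi\cdots$ for some ordering $\pi$ of the corners. Indeed, two occurrences of one corner must be separated by both of the others.

Let $D$ be upper reduced. By (R2), each of the three traces of $W_f$ contains at most two repetitions. Cut $W_f$ just before the second mark of each of them. This writes $W_f$ as a product of seven words, some possibly empty, each of the form
\[
\pi^m w,\qquad m\geq0,\quad w\text{ a proper prefix of }\pi.
\]
The \emph{type} of this factorization records $\pi$, $w$ and whether $m=0$, for each factor of each triangle. There are finitely many types.

\begin{lemma}\label{lem:types}
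For each type, the exponents $m$ that give an upper reduced diagram are the non-negative integer solutions of a system of linear equations and inequalities. The system can be written down in polynomial time. The corner weights are affine functions of the exponents, and the type determines which ends are repeated.
\end{lemma}

\begin{proof}
The trace of $\pi^mw$ on an edge is alternating, of length $2m$ plus a constant. The type determines whether it is empty and, if not, its first and last letters. Along a side of $e$, repetitions can therefore occur only at junctions of consecutive non-empty traces. The type determines which junctions give repetitions, and of which end. The positions of the repetitions and the length of the whole word are affine in the exponents.

Two words in a two-letter alphabet are equal exactly when they have the same length, the same first letter, and repetitions in the same positions. So, after discarding types with conflicting first letters or numbers of repetitions, being a diagram is a system of linear equations. The conditions $m=0$, $m\geq1$, $\deg c_i\geq1$ and $\deg c_i=1$ are linear as well. The rest of (R1) and (R2) depends only on the type.
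\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
The integer points of a rational polyhedron in a positive orthant form a finite union of translates of the monoid of integer points in its recession cone. This monoid is finitely generated, and the translates and generators are computable \cite[Chapters 16--17]{Sch}. Apply this to each system in Lemma \ref{lem:types}.

Given an integer point of the recession cone, let $a_f$ be the sum of its seven exponents in the triangle $f$. The equation for the length of $W_e$ becomes
\[
\sum_{f\text{ left of }e}a_f=\sum_{f\text{ right of }e}a_f.
\]
So the $a_f$ are the weights of a surface $\Sigma$ carried by $B$. Adding this point raises the weight of every corner of $f$ by $a_f$. It therefore adds $[\partial\Sigma]$ to the class of the diagram. The infinite coordinates are determined by the type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:NP}]
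Fix a type. The condition $s^+(D)>s$ adds one linear inequality $b_i-s_ia_i>0$ for each torus without a repetition, where $c_i(D)=a_i\nu_i+b_i\delta_i$. A feasible integer linear system has a solution of polynomial bit size \cite[Chapter 17]{Sch}. By Theorem \ref{thm:main}, a type and such a solution for an upper reduced diagram, together with the same data for a lower one, form a certificate.
\end{proof}

\section{Fibered knots and the Euler class}\label{sec:knots}

\subsection{The interval of slopes}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
Let $X$ be obtained from $M$ by drilling the interior singular orbits. Put $T_1=\partial M$, and let $s_2,\dots,s_n$ be the slopes of the fiber on the other tori. Filling along these slopes recovers $M$. No filling of $M$ is $S^2\times S^1$, since only $M(\lambda)$ has positive first Betti number, and it fibers with fiber of genus $g\geq1$.

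Let $u^*$ be the supremum of $u_1$ over those $u\in\mathcal{U}$ with $u_j>s_j$ for all $j\geq2$. Define $l^*$ symmetrically. By Theorem \ref{thm:main}, statement (1) holds with $I=(l^*,u^*)$. The fibration shows that $\lambda\in I$.

To compute $u^*$, add the conditions $u_j>s_j$ to the systems of Lemma \ref{lem:types}. If a feasible type has a repetition on $T_1$, then $u^*=+\infty$. Otherwise, as in the proof of Theorem \ref{thm:families}, the classes on $T_1$ form finitely many computable families $c_0+\sum k_jv_j$, with $\deg c_0>0$ and $\deg v_j\geq0$. The supremum of the slope on a family is $+\infty$ if some $v_j$ is a positive multiple of $\delta$. If not, it is the largest slope among $c_0$ and the $v_j$ of positive degree. So $u^*$ is computable and is a rational slope, possibly $\delta$. The same holds for $l^*$.

For (2) we use \cite[Theorem 1.4]{Hu}. Suppose that a foliation of $M(\alpha)$ restricts to meridian disks in the filling torus, and that their oriented boundary is $p'\mu+q'\lambda$ with $p'>0$. Let $a$ be its relative Euler number on a Seifert surface, taken with respect to the outward section. Hu's theorem says that the Euler class vanishes if and only if $aq'\equiv1\pmod{p'}$.

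On $M$, our plane field and the tangent planes of the fibers are both positively transverse to the flow. They are therefore homotopic, compatibly with the outward sections, and $a=1-2g$. The leaves in $M$ have oriented boundary $\alpha$, so the meridian disks have boundary $-\alpha$. If $p<0$, take $(p',q')=(-p,-q)$. If $p>0$, reverse the co-orientation and take $(p',q')=(p,q)$, with $a=2g-1$. In both cases the condition is $(2g-1)q\equiv1\pmod p$. A $\Q$-homology sphere with a taut foliation of zero Euler class has left-orderable fundamental group \cite{CD,BH}.
\end{proof}

\subsection{An Euler number formula for solutions}
For an orientation system $o$ and a triangle $f$, let $\sigma_f\in\{\pm1,\pm3\}$ be the number of edges of $f$ oriented along $\partial f$, minus the number oriented against it. A click does not change $\sigma_f$, so the lower and upper orientations give the same value.

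\begin{proposition}\label{prop:euler}
Let $\mathcal{T}$ be any of the triangulations of $S$ in the flip sequence. For every solution $(o,m)$,
\[
\partial S\cdot c(o,m)=-\frac12\sum_{f\in\mathcal{T}}\sigma_f .
\]
\end{proposition}

\begin{proof}
Let $\mathcal{T}$ be present at time $t_0$. Place the marks of the diagram of Lemma \ref{lem:alternating} at times other than $t_0$. The left side counts, with sign, the chords that cross time $t_0$ upward.

Let $e\in\mathcal{T}$, and let $x$ be the end at which $\partial S$ crosses $e$ from left to right. Let $N_L$ be the number of letters $x$ minus the number of letters $\bar x$ read on the left of $e$ before time $t_0$. Define $N_R$ likewise on the right. The chords at $e$ contribute $N_L-N_R$.

Put $\epsilon=1$ when $e$ points away from $x$, and $\epsilon=-1$ otherwise. Let $\epsilon_0$ be its value when $e$ is created, and let $\epsilon_L$ and $\epsilon_R$ be its values on the two sides at time $t_0$. By alternation, $N_L=(\epsilon_0-\epsilon_L)/2$ and $N_R=(\epsilon_0-\epsilon_R)/2$. So $e$ contributes $(\epsilon_R-\epsilon_L)/2$.

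The edge $e$ is oriented along the boundary of its left triangle when $\epsilon_L=1$, and along the boundary of its right triangle when $\epsilon_R=-1$. Summing over the edges of $\mathcal{T}$ gives the formula.
\end{proof}

\begin{example}\label{ex}
Suppose that the knot in Corollary \ref{cor:knots} has no interior singularities, so that $X=M$. Each tetrahedron is a flip in a quadrilateral. Order its four vertices counterclockwise, starting anywhere, and orient each edge from its earlier vertex to its later one. This is an orientation system with $\sigma_f=1$ for every $f$.

The sums of the $\rho(f,e)$ on the two sides of $e$ have the same parity. So \eqref{eq:system} asks for an integral $2$-chain $m$ with a prescribed boundary in the cellular chain complex of $(X,\partial X)$. One exists because $H_1(X,\partial X)=0$. Adding a triangulation $\mathcal{T}$ of the fiber to $m$ adds $\lambda$ to $c(o,m)$, and every triangle lies in some $\mathcal{T}$. So we can make $m\geq0$.

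There are $4g-2$ triangles in $\mathcal{T}$. By Proposition \ref{prop:euler}, we obtain solutions of class $-(2g-1)\mu+k\lambda$ for all large $k$. Clockwise orderings give $(2g-1)\mu+k\lambda$. Thus, in the coordinates $(\mu,\lambda)$, the set $\mathcal{A}$ contains the slopes $\pm(2g-1)/k$ for all large $k$. These slopes are accumulation points of the set of slopes that satisfy Hu's congruence.
\end{example}

\end{document}
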